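\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}\newcommand{\bC}{\mathbb C}
\newcommand{\bT}{\mathbb T}\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\eB}{\mathcal B}\newcommand{\eC}{\mathcal C}\newcommand{\eE}{\mathcal E}
\newcommand{\eK}{\mathcal K}\newcommand{\eL}{\mathcal L}\newcommand{\eZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}\newcommand{\ve}{\varepsilon}\newcommand{\om}{\omega}
\newcommand{\rr}{\mathsf r}\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\var}{var}
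\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Random Fourier series with non-Gaussian coefficients]{Critical points of multidimensional random Fourier series: non-Gaussian coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random Fourier series $X^\hbar$ on the torus $\bT^m$, with frequencies of size $1/\hbar$ and i.i.d.\ coefficients of mean $0$ and variance $1$. The coefficients may be discrete. We prove that the number of critical points of $X^\hbar$ satisfies a central limit theorem at the scale $\hbar^{-m/2}$ if and only if the coefficients have a finite fourth moment. The limiting variance is always positive and is an affine function of that moment. Heavier tails can produce stable limits. The case $m=1$ proves the conjectured central limit theorem for the real zeros of random trigonometric polynomials.
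\end{abstract}
\maketitle
\tableofcontents

\section{The main results}

\subsection{Motivation}
Prompted by Arnold's questions on the Morse theory of trigonometric polynomials with a given Newton polytope, Nicolaescu \cite{Ni} proved a central limit theorem for the number of critical points of a Gaussian Fourier series on $\bT^m=\bR^m/\bZ^m$ with a smooth radial frequency cutoff. He suggested that the coefficients need not be Gaussian.

To our knowledge this has remained open even on the circle, where it is essentially a question about the real zeros of
\begin{equation}\label{trig}
P_d(\theta)=\sum_{k=1}^d\bigl(A_k\cos k\theta+B_k\sin k\theta\bigr).
\end{equation}
Aguirre and Nguyen \cite[Conj.~1.2]{AN} conjecture, for this and other classical ensembles, that the standardized number of real zeros is asymptotically normal when the coefficients are subgaussian. They add that a moment of order $2+\ve$ might suffice.

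We answer these questions for Fourier series in every dimension, with a class of cutoffs that includes Arnold's polytopes. The threshold is the fourth moment.

\subsection{The problem}
Write $\br\om=1+|\om|$. A \emph{weight} is an even function $w:\bR^m\setminus0\to[0,\infty)$ with the following properties.
\begin{itemize}
\item[(W1)] $w$ is continuous almost everywhere, and $|\om|^2w(\om)\le C_p\br\om^{-p}$ for every $p$.
\item[(W2)] $w$ is $C^\infty$ and positive on some nonempty open set.
\end{itemize}
The nonzero radial Schwartz functions used in \cite{Ni} are weights. So is the indicator function of a convex body symmetric about the origin.

Let $\prec$ be the lexicographic order. Set $\psi_k(\theta)=\sqrt2\sin(2\pi k\cdot\theta)$ for $k\succ0$ and $\psi_k(\theta)=\sqrt2\cos(2\pi k\cdot\theta)$ for $k\prec0$. Let $N_k$ be independent copies of a real random variable $N$ with
\[
\bE N=0,\qquad \bE N^2=1.
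\]
For $0<\hbar\ll1$ consider the almost surely smooth function
\[
X^\hbar(\theta)=\hbar^{m/2}\sum_{k\in\bZ^m\setminus0}w(\om_k)^{1/2}N_k\psi_k(\theta),\qquad \om_k:=2\pi\hbar k.
\]
We denote by $Z(X^\hbar,B)\in[0,\infty]$ the number of its critical points in $B\subset\bT^m$. A Borel set $B$ is \emph{regular} if $\vol(B)>0$ and the $t$-neighborhood of $\partial B$ has volume $O(t)$. Boxes, balls and $\bT^m$ are regular.

\subsection{The Gaussian constants}
Let $D=m+m(m+1)/2$. We view $\bR^D$ as the space of pairs $z=(z',H)$, where $z'\in\bR^m$ and $H$ is a symmetric matrix. Set $s(\om)=(i\om,-\om\om^\top)\in\bC^D$ and $d'\om=(2\pi)^{-m}d\om$. Let $\nabla Y^0$ be the centered stationary Gaussian gradient field on $\bR^m$ for which $\Xi^0=(\nabla Y^0,\nabla^2Y^0)$ has covariance
\[
r(u)=\bE\bigl[\Xi^0(0)\Xi^0(u)^\top\bigr]=\int s(\om)\overline{s(\om)}^\top e^{-i\om\cdot u}w(\om)\,d'\om .
\]
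Write $\gamma_\Sigma$ for the centered Gaussian density with covariance $\Sigma$, and set
\[
F^0(dz)=\delta_0(dz')\,|\det H|\,dH,\qquad \eZ(\Sigma)=\int\gamma_\Sigma\,dF^0 .
\]
By the Kac--Rice formula, the zeros of $\nabla Y^0$ have intensity $\bar Z_0=\eZ(r(0))>0$. Their two-point function $\rho(u)$, $u\neq0$, is the integral of the density of $(\Xi^0(0),\Xi^0(u))$ against $F^0\otimes F^0$. Define
\[
\Phi(a)=\int\gamma_{r(0)}(z-a)\,F^0(dz),\qquad f_q=\nabla^q\Phi(0).
\]
We extend $f_q$ to a complex $q$-linear form on $\bC^D$. It vanishes for odd $q$. The limit laws involve
\[
S=\bar Z_0+\int_{\bR^m}\bigl(\rho(u)-\bar Z_0^2\bigr)du,\qquad
J(\om)=\tfrac12w(\om)f_2\bigl(s(\om),\overline{s(\om)}\bigr)\in\bR,\qquad
\Upsilon=\int J^2\,d'\om .
\]
We center by the mean of the Gaussian model:
\[
\Delta^\hbar(B):=Z(X^\hbar,B)-\hbar^{-m}\bar Z_\hbar\vol(B),\qquad
\bar Z_\hbar:=\eZ\Bigl(\hbar^m\sum_kw(\om_k)s(\om_k)\overline{s(\om_k)}^\top\Bigr).
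\]
Note that $\bar Z_\hbar\to\bar Z_0$. For Schwartz weights, Poisson summation gives $\bar Z_\hbar=\bar Z_0+O(\hbar^\infty)$.

\subsection{Statements of the main results}

\begin{theorem}\label{th1}
Suppose that $\bE N^4<\infty$ and set $\kappa=\bE N^4-3$. For any regular sets $B_1,\dots,B_l$, the vector $\bigl(\hbar^{m/2}\Delta^\hbar(B_i)\bigr)_i$ converges in law, as $\hbar\to0$, to a centered Gaussian vector with covariances
\[
S\vol(B_i\cap B_j)+\kappa\Upsilon\vol(B_i)\vol(B_j).
\]
Moreover $0<2\Upsilon<S<\infty$. Since $\kappa\ge-2$, the limiting variances are positive.
\end{theorem}

With discrete coefficients and $m\geq 2$, the critical set can be infinite with positive probability. To discuss moments we therefore use the number $Z^*$ of nondegenerate critical points.

\begin{theorem}\label{th2}
Suppose that $\bE N^4<\infty$, that $w$ has bounded support, and that $B$ is regular. Then $Z^*=Z^*(X^\hbar,B)$ satisfies
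\[
\bE Z^*=\hbar^{-m}\bar Z_\hbar\vol(B)+o(\hbar^{-m/2}),\qquad
\var Z^*\sim\hbar^{-m}\bigl(S\vol(B)+\kappa\Upsilon\vol(B)^2\bigr),
\]
and $(Z^*-\bE Z^*)/\sqrt{\var Z^*}$ converges in law to $\mathcal N(0,1)$.
\end{theorem}

The moment assumption cannot be weakened.

\begin{theorem}\label{th3}
Suppose that $\bE N^4=\infty$ and that $B$ is regular.
\begin{enumerate}
\item[(i)] There exists $c>0$ such that, for all constants $c_\hbar$ and all $R>0$,
\[
\limsup_{\hbar\to0,\ 1/\hbar\in\bZ}\bP\bigl[\,\hbar^{m/2}|Z(X^\hbar,B)-c_\hbar|>R\,\bigr]\ge c .
\]
\item[(ii)] Suppose that the sum of $j$ independent copies of $N^2-1$, divided by $b_j>0$, converges to a nondegenerate stable law of index $\alpha\in(1,2]$ with characteristic function $e^{-\Psi(t)}$. Then $\Delta^\hbar(B)/b_{\lfloor\hbar^{-m}\rfloor}$ converges to the nondegenerate $\alpha$-stable law with characteristic function
\[
\exp\Bigl(-\int\Psi\bigl(t\vol(B)J(\om)\bigr)\,d'\om\Bigr).
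\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let the coefficients in \eqref{trig} be independent copies of $N$. Let $Z_d$ be the number of zeros of $P_d$ in $[0,2\pi)$, with $Z_d=0$ if $P_d\equiv0$. If $\bE N^4<\infty$, then
\[
\bE Z_d=\frac{2d}{\sqrt3}+o(\sqrt d),\qquad \frac{\var Z_d}{d}\to c_G+\frac{2\kappa}{15},\qquad
\frac{Z_d-\bE Z_d}{\sqrt{\var Z_d}}\to\mathcal N(0,1)\ \text{ in law},
\]
where $c_G\approx0.558$ is the constant of the Gaussian case \cite{GW}. If instead $\bP[|N|>t]\sim ct^{-p}$ with $2<p<4$, then no affine normalization of $Z_d$ converges to $\mathcal N(0,1)$.
\end{corollary}

Thus \cite[Conj.~1.2]{AN} holds for the ensemble \eqref{trig}, and its extension to $2+\ve$ moments is false.

\begin{remark}
(a) The heat equation for $\gamma_\Sigma$ shows that $J/w$ is the derivative of $\eZ$ at $r(0)$ in the direction $\re(s\bar s^\top)$. Suppose that $w$ is radial and set $\mu_j=\int|\om|^jw\,d'\om$. Then $J/w$ is radial, so it can be computed by radial variations of $w$. By scaling, $\bar Z_0=C_m(\mu_4/\mu_2)^{m/2}$. Hence
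\begin{equation}\label{radial}
J(\om)=\frac m2\bar Z_0\Bigl(\frac{|\om|^4}{\mu_4}-\frac{|\om|^2}{\mu_2}\Bigr)w(\om).
\end{equation}

(b) When $\kappa\ne0$, the counts in disjoint regions remain correlated in the limit.

(c) We do not prove rates of convergence.
\end{remark}

\subsection{Outline of proofs}
We truncate the coefficients and discard small neighborhoods of the rational points with small denominators. On the rest of the torus, the number of critical points equals, with high probability, a Kac--Rice integral mollified at a polynomially small scale.

We expand the integrand in Hermite polynomials, although the field is not Gaussian. Once the terms of degree $0$ and $2$ are removed, the leading corrections in a two-point Edgeworth expansion vanish by orthogonality. This gives the Gaussian bound for the tail of the Hermite series. Each term of degree at least $4$ is close to a multilinear form, to which the invariance principle applies. The term of degree $2$ contains the sum $\sum_kJ(\om_k)(N_k^2-1)$, which accounts for all the dependence on the law of $N$.

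The analytic input is Proposition \ref{key}. It is proved in Appendix \ref{app}.

\subsection{Related results}
For Gaussian coefficients, the central limit theorem for \eqref{trig} is due to Granville and Wigman \cite{GW}. Aza\"is and Le\'on \cite{AL} gave a proof by Wiener chaos, a method used in higher dimensions in \cite{EL,Ni}. The Gaussian theory now includes square integrable covariances (Gass \cite{Ga}), all cumulants (Ancona, Gass, Letendre and Stecconi \cite{AGLS}), and a nearly optimal rate for \eqref{trig} (Huang, Su and Wang \cite{HSW}). Our proof that the variance is positive follows the spectral argument of \cite{Ga}.

The closest non-Gaussian results are one-dimensional. Bally, Caramellino and Poly \cite{BCP} discovered the kurtosis term in the variance, under a Doeblin condition and with all moments finite. Do, H.~Nguyen and O.~Nguyen \cite{DNN} proved the variance formula in Corollary \ref{cor} for all laws with a sufficiently high moment. Neither paper gives a limit law. From them we take the combination of a mollified Kac--Rice formula with an Edgeworth expansion, and from \cite{DNN} the removal of nearly rational points. The use of Dirichlet's theorem and high-order differences in Lemma \ref{arith} is inspired by Cook and Nguyen \cite{CN}. Unlike the two-point estimate of \cite{DNN}, that lemma puts no joint Diophantine condition on the two points.

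Angst and Poly \cite{AP} combined Hermite expansions with the invariance principle to treat smooth functionals of \eqref{trig}, a class that does not contain the number of zeros. We use the same combination in Subsection \ref{ss:clt}. The central limit theorem of \cite{AN} for Weyl polynomials relies on the localization of the Weyl basis, which the trigonometric basis lacks.

\section{Proofs of the main results}

Throughout, $\hbar$ is small and tends to $0$, possibly along a sequence. We set
\[
L=1/\hbar,\qquad n=L^m,\qquad \bT_L=\bR^m/L\bZ^m .
\]
The constants $c,C>0$ do not depend on $\hbar$, on $k$, or on points of $\bT_L$. They may depend on $w$, on the law of $N$, and on parameters that are held fixed. We often use $\sum_k\br{\om_k}^{-2m}\le Cn$.

\subsection{Truncation and rescaling}
Let $T=T_\hbar$ satisfy
\[
T\to\infty,\qquad \tau:=T/\sqrt n\to0 .
\]
It will be specified in Subsections \ref{ss:clt} and \ref{ss:heavy}. Set
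\[
T_k=T\br{\om_k}^m,\qquad \nu=\bE[N^2;|N|>T],\qquad \beta=\bE\bigl[|N|\min(|N|,T)^3\bigr],\qquad\lambda=\beta/n .
\]
Then $\nu\to0$, $\beta\to\bE N^4\in[1,\infty]$ and $c/n\le\lambda\le\tau^2$.

Let $\iota_k\in\{0,\pm1\}$ be random variables, independent of each other and of the $N_k$, such that $\bE\iota_k=T_k^{-1}\bE[N;|N|>T_k]$ and $\bP[\iota_k\neq0]=|\bE\iota_k|$. Define
\[
\xi_k=N_k\mathbf 1_{\{|N_k|\le T_k\}}+T_k\iota_k,\qquad \sigma_k^2=\bE\xi_k^2=\sigma_{-k}^2 .
\]
The $\xi_k$ are independent and centered, and
\begin{equation}\label{mom}
|\xi_k|\le2T_k,\qquad|\sigma_k^2-1|\le2\nu,\qquad \bE|\xi_k|^j\le C_j\beta T^{j-4}\br{\om_k}^{jm}\quad(j\ge4).
\end{equation}
Let $\eE$ be the event that $|N_k|\le T_k$ and $\iota_k=0$ for all $k$. Then
\begin{equation}\label{pi}
\bP[\eE]=\prod_k(1-\pi_k),\qquad 0\le \pi_k\le2T_k^{-1}\bE\bigl[|N|;|N|>T_k\bigr].
\end{equation}
On $\eE$, the function $X^\hbar(x/L)$ coincides with
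\[
Y(x)=n^{-1/2}\sum_kw(\om_k)^{1/2}\xi_k\psi_k(x/L),\qquad x\in\bT_L .
\]
The derivatives of $Y$ of orders $1,2,3$ are surely bounded by $CT\sqrt n\le n$. We write
\[
\Xi(x)=\bigl(\nabla Y(x),\nabla^2Y(x)\bigr)=n^{-1/2}\sum_k\xi_kv_k(x),
\]
so that
\begin{equation}\label{vk}
v_{-k}(x)+iv_k(x)=\sqrt{2w(\om_k)}\,s(\om_k)e^{i\om_k\cdot x},\qquad k\succ0 .
\end{equation}
Hence
\[
r_\hbar(u):=\bE\bigl[\Xi(x)\Xi(x+u)^\top\bigr]=\frac1n\sum_k\sigma_k^2w(\om_k)s(\om_k)\overline{s(\om_k)}^\top e^{-i\om_k\cdot u}.
\]
By (W1), these Riemann sums are bounded and converge pointwise to $r$. By Parseval's identity, $\int_{\bT_L}|r_\hbar|^2\to\int_{\bR^m}|r|^2$. Identifying $\bT_L$ with $[-L/2,L/2)^m$ and extending by zero, we deduce that
\begin{equation}\label{rconv}
r_\hbar\to r\ \text{ in }L^2(\bR^m),\qquad\text{and therefore}\qquad\|r_\hbar\|_{L^1}=o(\sqrt n).
\end{equation}

\subsection{The key estimate}
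Fix $\eta=\frac1{100}(m+D)^{-2}$. The \emph{major arcs} form the set
\[
\fM=\bigl\{x\in\bT_L:\ \text{for some integer }1\le q\le L^\eta,\ \ \max_j\dist(qx_j/L,\bZ)\le L^{2\eta-1}\bigr\}.
\]
It is a union of cubes of side at least $1$ whose volumes add up to at most $Cn^{3\eta}$.

A random vector is \emph{tame} if it has the form $n^{-1/2}\sum_ka_k\xi_k$ with $|a_k|\le C_p\br{\om_k}^{-p}$ for all $p$. The derivatives of $Y$ of positive order are tame.

A tame vector $V\in\bR^d$ is \emph{local at $x$} if $V=\ell\bigl(Y(x+\cdot)\bigr)$ for a real linear map $\ell$, applied term by term, with the following property. Its \emph{symbol} $g(\om)=\ell(y\mapsto e^{i\om\cdot y})\in\bC^d$ belongs to a fixed family of real analytic maps, compact in $C^\infty(\bR^m)$, each of which has $\bR$-linearly independent components. Examples are $\nabla Y(x)$, $\Xi(x)$ and
\begin{equation}\label{dd}
\Bigl(\nabla Y(x),\ \frac{\nabla Y(x+u)-\nabla Y(x)}{|u|}\Bigr),\qquad0<|u|\le1 .
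\end{equation}
In the last example the family is compactified by the symbols $(i\om,-(\om\cdot e)\om)$, $|e|=1$.

\begin{proposition}\label{key}
Fix $K\ge2$, $p\ge0$ and $\delta>0$. Tame vectors have bounded moments of every order, and the following hold for small $\hbar$.
\begin{enumerate}
\item[(i)] Let $V$ be local at $x$ and let $W$ be tame. Then
\[
\bE\bigl[(1+|W|)^p;\,V\in\mathcal Q\bigr]\le C|\mathcal Q|
\]
for every box $\mathcal Q$ whose sides are at least $n^{-1/4}$. If $x\notin\fM$, it suffices that the sides be at least $n^{-K}$.
\item[(ii)] Let $V=\Xi(x)$ or $V=(\Xi(x),\Xi(y))$, where $x,y\notin\fM$ and $\dist(x,y)\ge\delta$. Then the covariance $\Gamma$ of $V$ satisfies $\Gamma\ge c$. If $G$ is an independent standard Gaussian vector, the density $\mathsf p$ of $V+n^{-K}G$ satisfies
\[
\bigl|\mathsf p(z)-(1+\eL_3+\eL_4+\eL_6)\gamma_\Gamma(z)\bigr|\le C\lambda\tau(1+|z|)^{-p}.
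\]
Here $\eL_j$ is a homogeneous differential operator of order $j$ with coefficients independent of $z$. These coefficients are $O(\sqrt\lambda)$ for $j=3$ and $O(\lambda)$ for $j=4,6$.
\end{enumerate}
\end{proposition}

\subsection{An exact Kac--Rice formula}
Fix a smooth even probability density $\phi$ supported in the unit ball of $\bR^m$. For a regular set $B$ define
\[
\ve=n^{-m-D-3},\qquad F(z',H)=\ve^{-m}\phi(z'/\ve)|\det H|,\qquad \eB=LB\setminus\fM .
\]
For $R:\bR^D\to\bR$ set $U(R)=\int_\eB R(\Xi(x))\,dx$.

\begin{lemma}\label{exact}
With probability $1-O(n^{-2})$, the critical points of $Y$ in $\eB$ are nondegenerate and $Z(Y,\eB)=U(F)$. With probability $1-o(1)$ we have $Z(Y,\fM)\le n^{1/4}$.
\end{lemma}

\begin{proof}
Let $A\subset\bT_L$ be covered by $a$ unit cubes, and let $\varrho\le1\le M$. Suppose that Proposition \ref{key}(i) applies to boxes of side $\varrho$ at all points of $A$. Consider the event that both of the following hold:
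\begin{itemize}
\item the second and third derivatives of $Y$ are bounded by $M$ within distance $1$ of $A$;
\item at some point of $\bar A$ we have $|\nabla Y|\le\varrho$, and $\nabla^2Y$ has an eigenvalue in $[-\varrho,\varrho]$.
\end{itemize}
We claim that its probability is at most
\begin{equation}\label{net}
CaM^{m+D}\varrho .
\end{equation}
A maximal $\varrho/M$-separated subset of $A$ has at most $Ca(M/\varrho)^m$ points. At one of them $\Xi$ must lie in the set where $|z'|\le2\varrho$, $\|H\|\le M$, and $H$ has an eigenvalue in $[-2\varrho,2\varrho]$. Integrating along the lines $H+t\mathbf 1$, we see that the $C\varrho$-neighborhood of this set has volume $O(\varrho^{m+1}M^D)$. Proposition \ref{key}(i) now gives \eqref{net}.

First take $A=\eB$, $M=n$ and $\varrho=\ve$. Then \eqref{net} is $O(n^{-2})$. The $t$-neighborhood of $\partial\eB$ has volume $O(nt)$, so at most $Cn(n/\ve)^{m-1}$ points of the above net lie within $\ve/n$ of $\partial\eB$. At each of them $\bP[|\nabla Y|\le2\ve]\le C\ve^m$. Thus, with probability $1-O(n^{-2})$, the compact set $\{x\in\bar\eB:|\nabla Y(x)|\le\ve\}$ lies in the interior of $\eB$, and $\nabla^2Y$ is invertible on it. The number of solutions of $\nabla Y=z'$ in $\eB$ is then finite and constant for $|z'|\le\ve$. The area formula gives $Z(Y,\eB)=U(F)$.

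Next take $A=\fM$, $M=n^{2\eta}$ and $\varrho=M^{-m-D-2}\ge n^{-1/4}$. By the inequalities of Sobolev and Chebyshev, the derivative bound fails with probability $O(n^{3\eta}M^{-2})=o(1)$. The quantity \eqref{net} has the same order. Outside these two events, Taylor's formula shows that the critical points in $\fM$ are $\varrho/M$-separated. Their number is at most $Cn^{3\eta}(M/\varrho)^m\le n^{1/4}$.
\end{proof}

\begin{lemma}\label{near}
Uniformly in $x\notin\fM$ and for fixed $\delta\le1$, we have
\[
\int_{|u|\le\delta}\bE\bigl[F(\Xi(x))F(\Xi(x+u))\bigr]du\le\bar Z_0+C\delta+o(1),
\]
with $C$ independent of $\delta$. Moreover $\rho(u)\le C|u|^{1-m}$ for $0<|u|\le1$.
\end{lemma}

\begin{proof}
The gradient of $F$ is $O(\ve^{-m-1}(1+|z|)^m)$. Hence, if $K$ is large, adding $n^{-K}G$ changes the expectations of $F$ and $F\otimes F$ by $O(n^{-2})$. Proposition \ref{key}(ii) then shows that, at points outside $\fM$ and for fixed $u\neq0$,
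\begin{equation}\label{llt}
\bE F(\Xi(x))\to\bar Z_0,\qquad \bE\bigl[F(\Xi(x))F(\Xi(x+u))\bigr]\to\rho(u).
\end{equation}

Let $(V_1,V_2)$ be the vector \eqref{dd}, and let $e=u/|u|$ and $H=\nabla^2Y(x)$. By Taylor's formula, $W=(He-V_2)/|u|$ is tame. If $F(\Xi(x))F(\Xi(x+u))\neq0$, then $|V_1|\le\ve$, $|V_2|\le2\ve/|u|$, and
\[
|\det H|\le|He|\,\|H\|^{m-1}\le\bigl(2\ve/|u|+|u||W|\bigr)\|H\|^{m-1}.
\]
Proposition \ref{key}(i) gives
\[
\bE\bigl[F(\Xi(x))F(\Xi(x+u))\bigr]\le C|u|^{-m}\bigl(\ve/|u|+|u|\bigr).
\]
With \eqref{llt}, this proves the bound on $\rho$. It also shows that, for fixed $A>1$, the region $A\ve\le|u|\le\delta$ contributes at most $C(A^{-1}+\delta)$.

For $|u|\le A\ve$, the sure bounds on the derivatives give
\[
F(\Xi(x+u))=\ve^{-m}\phi\bigl((V_1+Hu)/\ve\bigr)|\det H|+O_A(n^{m+1}\ve^{1-m}).
\]
The first term has integral at most $1$ over $u\in\bR^m$. So this region contributes at most $(1+o(1))\bE F(\Xi(x))$. Use \eqref{llt} and let $A\to\infty$.
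\end{proof}

\subsection{A Gaussian interlude}
For a covariance matrix $\Sigma$ and a $D\times D$ matrix $\rr$, write $\Gamma(\rr)=\bigl[\begin{smallmatrix}\Sigma&\rr\\\rr^\top&\Sigma\end{smallmatrix}\bigr]$. We have the classical identity
\begin{equation}\label{heat}
\partial_{\rr_{ij}}\gamma_{\Gamma(\rr)}(z,\tilde z)=\partial_{z_i}\partial_{\tilde z_j}\gamma_{\Gamma(\rr)}(z,\tilde z).
\end{equation}
Set $\rho_q(u)=\frac1{q!}\langle f_q,r(u)^{\otimes q}f_q\rangle$, so that $\rho_0=\bar Z_0^2$ and $\rho_1=0$. For $q\ge2$ set $S_q=\int\rho_q$.

\begin{lemma}\label{const}
We have $S=\sum_{q\ge2}S_q<\infty$, with $S_q\ge0$, $S_2=2\Upsilon>0$ and $S_4>0$.
\end{lemma}

\begin{proof}
Take $\Sigma=r(0)$ and let $\eK(\rr)=\int\gamma_{\Gamma(\rr)}\,d(F^0\otimes F^0)$, so that $\rho(u)=\eK(r(u))$. The matrix $\Gamma(r(u))$ is nondegenerate for $u\ne0$, by Proposition \ref{key}(ii) in the limit. The function $\eK$ is analytic near $0$. By \eqref{heat}, its Taylor term of degree $q$ is $\frac1{q!}\langle f_q,\rr^{\otimes q}f_q\rangle$. Since $r$ vanishes at infinity, there exists $R_0$ such that
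\begin{equation}\label{far}
\rho(u)=\sum_q\rho_q(u),\qquad\sum_{q\ge2}|\rho_q(u)|\le C|r(u)|^2\qquad(|u|\ge R_0).
\end{equation}
With Lemma \ref{near}, this shows that $\rho-\rho_0$ is integrable.

Choose a unit cube $A_1$ and a cube $A_2\supset A_1$ such that $a(u):=|A_1\cap(A_2-u)|$ equals $1$ for $|u|\le R_0$. Let $Z_i$ be the number of zeros of $\nabla Y^0$ in $A_i$. We use the Kac--Rice formulas for the first two factorial moments of the zeros of a smooth nondegenerate Gaussian map \cite[Thms.~6.2, 6.3, Prop.~6.5]{AW}. They give $Z_i\in L^2$ and $\bE Z_1Z_2=\bar Z_0+\int a\rho$.

Let $Z_2^t$ count the zeros in $A_2$ of $\nabla Y^t=t\nabla Y^0+\sqrt{1-t^2}\,\nabla\tilde Y^0$, where $\nabla\tilde Y^0$ is an independent copy. Apply the Kac--Rice formula to $(x,y)\mapsto(\nabla Y^0(x),\nabla Y^t(y))$. For small $t>0$ we get
\[
\bE Z_1Z_2^t=\int a(u)\eK(tr(u))\,du=\sum_qt^q\int a\rho_q .
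\]
By Mehler's formula, the left side is $\sum_qt^q\bE[\mathcal P_qZ_1\,\mathcal P_qZ_2]$, where $\mathcal P_q$ projects on the $q$-th Wiener chaos. Comparing coefficients and summing over $q$, we obtain $\bar Z_0+\int a\rho=\sum_q\int a\rho_q$. By \eqref{far}, $\int(1-a)(\rho-\rho_0)=\sum_{q\ge2}\int(1-a)\rho_q$. Adding the two identities gives $S=\sum_{q\ge2}S_q$.

By Plancherel's theorem,
\[
S_q=\frac1{q!}\int_{\om^1+\dots+\om^q=0}\bigl|f_q\bigl(s(\om^1),\dots,s(\om^q)\bigr)\bigr|^2\prod_jw(\om^j)\,d'\om^1\cdots d'\om^{q-1}.
\]
Thus $S_q\ge0$ and $S_2=2\Upsilon$. For even $q$, the product of the weights is positive on a nonempty open subset of the domain, by (W2) and evenness. It remains to show that, for $q=2,4$, the polynomial $f_q(s(\om^1),\dots,s(\om^q))$ is not identically zero on the domain.

The gradient and the Hessian at a point are independent. So $\Phi(z',0)=\bar Z_0\exp(-\frac12z'\cdot\Lambda^{-1}z')$, where $\Lambda$ is the covariance of $\nabla Y^0(0)$. At $(t\om,-t\om)$ and $(t\om,-t\om,t\om,-t\om)$ the two polynomials therefore equal
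\[
-\bar Z_0(\om\cdot\Lambda^{-1}\om)t^2+O(t^3)\qquad\text{and}\qquad3\bar Z_0(\om\cdot\Lambda^{-1}\om)^2t^4+O(t^5).\qedhere
\]
\end{proof}

\subsection{Hermite decomposition and variance estimates}
From now on $\Sigma=r_\hbar(0)$. Let $F=\sum_qF_q$ be the Hermite decomposition in $L^2(\gamma_\Sigma)$, and let $F_{>Q}=F-\sum_{q\le Q}F_q$. The polynomial $F_q$ vanishes for odd $q$. Its homogeneous part of degree $q$ is $\frac1{q!}f^\hbar_q(z,\dots,z)$, where
\[
f_q^\hbar=\int F(z)(-\nabla)^q\gamma_\Sigma(z)\,dz\to f_q .
\]
Since $\eZ$ is smooth, \eqref{mom} gives $F_0=\bar Z_\hbar+O(\nu+\ve)$. By Lemma \ref{exact}, on $\eE$ minus an event of probability $o(1)$,
\begin{equation}\label{reduce}
\Delta^\hbar(B)=U(F_{>0})+O(n^{1/4}+n\nu).
\end{equation}

\begin{proposition}\label{variance}
For fixed $q\ge4$ and $Q\ge2$,
\[
\frac1n\bE\,U(F_q)^2=\vol(B)S_q+o(\beta),\qquad\frac1n\bE\,U(F_{>Q})^2\le\vol(B)\sum_{j>Q}S_j+o(\beta).
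\]
\end{proposition}

\begin{proof}
Let $R$ be $F_q$ or $F_{>Q}$. It is even, and orthogonal in $L^2(\gamma_\Sigma)$ to all polynomials of degree at most $3$. Also $\int|R|(1+|z|)^{-p}dz\le C$ for some fixed $p$. Set $\eK_R(\rr)=\int(R\otimes R)\gamma_{\Gamma(\rr)}$, and fix $\delta\in(0,1]$.

\smallskip\noindent{\bf Step 1. Comparison away from the diagonal.}
Let $x,y\in\eB$ be at distance at least $\delta$, and let $\rr=r_\hbar(y-x)$. We claim that
\begin{equation}\label{comp}
\bE\bigl[R(\Xi(x))R(\Xi(y))\bigr]=\eK_R(\rr)+O(\lambda\tau+\lambda|\rr|),\qquad|\eK_R(\rr)|\le C|\rr|^2 .
\end{equation}
As in Lemma \ref{near}, adding $n^{-K}G$ costs $O(n^{-2})=O(\lambda\tau)$ if $K$ is large. We may therefore integrate $R\otimes R$ against the expansion in Proposition \ref{key}(ii). The term with $\eL_3$ vanishes by parity.

By convexity, $\Gamma(t\rr)\ge c$ for $0\le t\le1$. So replacing $\Gamma(\rr)$ by $\Gamma(0)$ in the terms with $\eL_4$ and $\eL_6$ costs $O(\lambda|\rr|)$. These terms then become linear combinations of products
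\[
\int R\,\partial^a\gamma_\Sigma\cdot\int R\,\partial^b\gamma_\Sigma,\qquad|a|+|b|\le6 .
\]
Every such product is zero, because $\min(|a|,|b|)\le3$. This proves the first claim. By \eqref{heat}, $\eK_R$ and its first derivatives vanish at $0$, which proves the second.

\smallskip\noindent{\bf Step 2. Integration.}
By \eqref{rconv}, the error in \eqref{comp} has integral $o(n^2\lambda)=o(n\beta)$ over $\eB\times\eB$.

For a Gaussian pair with covariance $\Gamma(\rr)$, Hermite components of different degrees are orthogonal, and $\eK_{F_j}(\rr)=\frac1{j!}\langle f_j^\hbar,\rr^{\otimes j}f_j^\hbar\rangle$. Hence $\eK_R(r_\hbar(u))$ converges, for $u\neq0$, to a function $\rho_R(u)$. It equals $\rho_q$ if $R=F_q$, and $\rho-\sum_{j\le Q}\rho_j$ if $R=F_{>Q}$. Also $|\eB\cap(\eB-u)|/n\to\vol(B)$. The majorants $C|r_\hbar|^2$ converge in $L^1$, so
\[
\frac1n\iint_{\eB\times\eB,\ \dist(x,y)\ge\delta}\bE\bigl[R(\Xi(x))R(\Xi(y))\bigr]dx\,dy=\vol(B)\int_{|u|\ge\delta}\rho_R+o(\beta).
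\]

\smallskip\noindent{\bf Step 3. Near the diagonal.}
By Proposition \ref{key}, the products $F_i(\Xi(x))F_j(\Xi(y))$ and $F(\Xi(x))F_j(\Xi(y))$ are bounded in $L^1$, uniformly in $x,y\in\eB$. After division by $n$, the pairs at distance less than $\delta$ thus contribute $O(\delta)$ if $R=F_q$. By Lemma \ref{near}, they contribute at most $\vol(B)\bar Z_0+C\delta+o(1)$ if $R=F_{>Q}$. The constants in this step do not depend on $\delta$. Let $\delta\to0$ and use Lemma \ref{const}.
\end{proof}

\subsection{Multilinear forms}
Given regular sets $B_i$ and real numbers $t_i$, let $\varphi=\sum_it_i\mathbf 1_{\eB_i}$. We extend the notation by setting $U(R)=\int\varphi(x)R(\Xi(x))\,dx$. Put
\[
m_1=\sum_it_i\vol(B_i),\qquad m_2=\sum_{i,j}t_it_j\vol(B_i\cap B_j).
\]
Let $\mathfrak H$ be the space $\ell^2(\bZ^m\setminus0)$ with weights $\sigma_k^2$. For even $q\ge2$ define the symmetric kernel
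\[
h_q(k_1,\dots,k_q)=\frac{n^{-(q+1)/2}}{q!}\int\varphi(x)f_q^\hbar\bigl(v_{k_1}(x),\dots,v_{k_q}(x)\bigr)dx .
\]
Let $h_q^\circ$ be its restriction to tuples of distinct indices, and let $M_q=\sum h_q^\circ(k_1,\dots,k_q)\xi_{k_1}\cdots\xi_{k_q}$. Thus $\bE M_q^2=q!\|h_q^\circ\|^2$.

Each summation over a shared index produces a factor $n^{-1}\sum_k\sigma_k^2v_k(x)v_k(y)^\top=r_\hbar(y-x)$. Write $\otimes_j$ for the contraction of $j$ indices, $0<j<q$. Since $r_\hbar$ is bounded, \eqref{rconv} and Young's inequality give
\begin{gather}
q!\|h_q\|^2\to m_2S_q,\qquad \|h_q\otimes_jh_q\|^2\le\frac Cn\bigl\||r_\hbar|*|r_\hbar|\bigr\|_{L^2(\bT_L)}^2\le\frac Cn\|r_\hbar\|_{L^1}^2\to0,\label{contr}\\
\sup_k\|h_q(k,\cdot)\|^2\le\frac Cn\|r_\hbar\|_{L^1}\to0.\label{infl}
\end{gather}

Let $q\ge4$. In the same way $\sum_k\|h_q(k,k,\cdot)\|^2\le Cn^{-1}\|r_\hbar\|_{L^1}$, so $\|h_q-h_q^\circ\|\to0$. Every monomial of $n^{-1/2}U(F_q)-M_q$ involves fewer than $q$ distinct variables, so this difference is orthogonal to $M_q$. Its second moment is therefore $n^{-1}\bE U(F_q)^2-\bE M_q^2$. Proposition \ref{variance} now shows, for one set and then by linearity in general, that
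\begin{equation}\label{multi}
\bigl\|n^{-1/2}U(F_q)-M_q\bigr\|_{L^2}\to0\qquad\text{if }q\ge4\text{ and }\bE N^4<\infty .
\end{equation}

For $q=2$ we have the identity
\begin{equation}\label{two}
n^{-1/2}U(F_2)=M_2+\sum_kh_2(k,k)(\xi_k^2-\sigma_k^2).
\end{equation}
By \eqref{vk}, for $k\succ0$ and $s=s(\om_k)$,
\[
f_2^\hbar(v_{\mp k},v_{\mp k})=w(\om_k)\Bigl(f_2^\hbar(s,\bar s)\pm\re\bigl(f_2^\hbar(s,s)e^{2i\om_k\cdot x}\bigr)\Bigr).
\]
Bessel's inequality gives $\sum_k|n^{-1}\int\varphi\,e^{2i\om_k\cdot x}dx|^2\le C$. Therefore
\begin{equation}\label{diag}
\sqrt n\,h_2(k,k)=m_1J(\om_k)+e_k=O(1),\qquad\sum_k\br{\om_k}^{4m}e_k^2=o(n).
\end{equation}
It follows that $\sum_kh_2(k,k)^2\to m_1^2\Upsilon$ and $\bE M_2^2\to m_2S_2-2m_1^2\Upsilon$. The diagonal part of $h_2$ tends to $0$ in operator norm, and $\|h_2\|$ is bounded. So the contractions of $h_q^\circ$ tend to $0$ for $q=2$, as they do for $q\ge4$.

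\subsection{Proof of Theorem \ref{th1}}\label{ss:clt}
The inequalities between the constants follow from Lemma \ref{const}. Let $\tau\to0$ so slowly that $T\to\infty$ and $\tau^{-4}\bE[N^4;|N|>\tau\sqrt n]\to0$. Then \eqref{pi} and the definition of $\xi_k$ give
\begin{equation}\label{choice}
\bP[\eE^c]=o(1/n),\qquad n\nu\to0,\qquad\sup_k\|\xi_k-N_k\|_{L^4}\to0 .
\end{equation}
Fix $Q\ge2$. Set $\xi_k'=\xi_k^2-\sigma_k^2$ and $d_k=h_2(k,k)$, and define
\[
\Pi_Q=\sum_kd_k\xi_k'+\sum_{2\le q\le Q,\ q\text{ even}}M_q .
\]
By \eqref{multi}, \eqref{two} and Proposition \ref{variance},
\begin{equation}\label{approx}
\lim_{Q\to\infty}\limsup_{\hbar\to0}\bigl\|n^{-1/2}U(F_{>0})-\Pi_Q\bigr\|_{L^2}=0 .
\end{equation}

We use Lindeberg's method, as in \cite{MOO,NPR}. Replace the pairs $(\xi_k,\xi_k')$, one at a time, by independent centered Gaussian pairs $(G_k,G_k')$ with the same covariances. This does not change the second moment of $\Pi_Q$. At step $k$, the hybrid is $\xi_kD_k+d_k\xi_k'$ plus a term that does not involve the $k$-th pair. Here $D_k$ is a multilinear polynomial of degree less than $Q$ in the other $\xi_j$ or $G_j$.

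By \eqref{contr} and \eqref{infl}, $\sum_k\|D_k\|_{L^2}^2\le C$ and $\sup_k\|D_k\|_{L^2}\to0$. The $L^3$ and $L^2$ norms are comparable on multilinear polynomials of bounded degree in independent centered variables with bounded kurtosis \cite[\S3]{MOO}. Hence $\sum_k\bE|D_k|^3\to0$.

Take a test function with three bounded derivatives. By Taylor's formula, the total change in its expectation is at most
\[
C\sum_k\bE|D_k|^3+C\sum_kd_k^2\,\bE\bigl[(\xi_k')^2\min(1,|d_k\xi_k'|)\bigr]+C\sum_k|d_k|^3 .
\]
This tends to $0$ by \eqref{diag} and \eqref{choice}.

After the replacement, the summands of $\Pi_Q$ lie in Wiener chaoses of the distinct orders $1,2,4,\dots$. Their variances converge and their contractions tend to $0$. By the theorems of Nualart--Peccati and Peccati--Tudor \cite[Thms.~5.2.7, 6.2.3]{NP}, such variables converge jointly to independent Gaussians. The limit of $\Pi_Q$ is therefore centered normal with variance
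\[
(\kappa+2)m_1^2\Upsilon-2m_1^2\Upsilon+m_2\sum_{2\le q\le Q}S_q .
\]
By \eqref{approx} and Lemma \ref{const},
\begin{equation}\label{Uclt}
n^{-1/2}U(F_{>0})\to\mathcal N(0,\,m_2S+\kappa m_1^2\Upsilon)
\end{equation}
in law, and the second moments converge. The theorem follows from \eqref{reduce}, \eqref{choice} and the Cram\'er--Wold device.\qed

\subsection{Proof of Theorem \ref{th2}}\label{ss:mom}
Keep the same $T$. We first improve Lemma \ref{exact} to
\begin{equation}\label{major}
\bP\bigl[Z(Y,\fM)>n^{1/4}\bigr]=O(n^{-2}).
\end{equation}
Cover $\fM$ by $O(n^{3\eta})$ unit balls, and let $x_0$ be one of the centers. Since $w$ has bounded support, $f(z)=\nabla Y(x_0+z)$ is entire on $\bC^m$, and $f$ and its derivatives are tame on bounded sets. Fix an integer $p>3/\eta$, and set $M=n^\eta$ and $\varrho=M^{-2m}$. By Sobolev's inequality and the moment bounds for tame vectors, we have $\|df\|\le M$ on $\{|z|\le p+1\}$ with probability $1-O(n^{-3})$. Assume that this holds, and consider the $p$ spheres $\mathcal S_j=\{z\in\bC^m:|z|=j+1\}$, $1\le j\le p$.

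Suppose that $|f|\ge\varrho$ on some $\mathcal S_j$. Then $f$ has finitely many zeros inside $\mathcal S_j$. Their number, with multiplicities, is the degree of $f/|f|$ on $\mathcal S_j$. This is at most $C(M/\varrho)^{2m-1}\le Cn^{4m^2\eta}$.

Otherwise, choose for each $j$ a maximal $\varrho/M$-separated subset of $\{z\in\mathcal S_j:|\im z|\ge\varrho/M\}$. Each of these nets contains a point $z_j=x_j+iy_j$ with $|f(z_j)|\le C\varrho$. For fixed $z_1,\dots,z_p$, the vector $\bigl(\re f(z_j),\im f(z_j)/|y_j|\bigr)_j$ has the symbol
\[
\Bigl(i\om\,e^{i\om\cdot x_j}\cosh(\om\cdot y_j),\ -\om\,e^{i\om\cdot x_j}\frac{\sinh(\om\cdot y_j)}{|y_j|}\Bigr)_j .
\]
The $|z_j|$ are distinct, so the components are $\bR$-linearly independent, and they remain so in the limits $y_j\to0$. The vector is thus local at $x_0$. By Proposition \ref{key}(i),
\[
\bP\bigl[\,|f(z_j)|\le C\varrho\ \text{ for all }j\,\bigr]\le C\prod_j\varrho^{2m}|y_j|^{-m}.
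\]
The part of $\mathcal S_j$ where $|\im z|\le t$ has area $O(t^m)$. So the sum of $|y_j|^{-m}$ over the $j$-th net is $O((M/\varrho)^{2m-1}\log n)$. This case therefore has probability $O\bigl((\varrho M^{2m-1}\log n)^p\bigr)=O(n^{-3})$. Summing over the balls proves \eqref{major}.

By \eqref{choice}, \eqref{major} and Lemma \ref{exact}, outside an event of probability $o(1/n)$ we have
\[
\zeta:=n^{-1/2}\bigl(Z^*-n\bar Z_\hbar\vol(B)\bigr)=n^{-1/2}U(F_{>0})+O(n^{-1/4}).
\]
In the variables $e^{2\pi i\theta_j}$, nondegenerate critical points are isolated solutions of $m$ polynomial equations of degree $O(L)$. B\'ezout's theorem gives $Z^*\le Cn$. The exceptional event thus contributes $o(1)$ to $\bE\zeta^2$. By \eqref{Uclt} and the convergence of second moments, $n^{-1}U(F_{>0})^2$ is uniformly integrable along any sequence $\hbar\to0$. Hence so is $\zeta^2$, and $\zeta$ converges to the normal limit together with its first two moments.\qed

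\subsection{Proof of Theorem \ref{th3}}\label{ss:heavy}
Now $\beta\to\infty$. Apply Proposition \ref{variance} with $Q=2$, together with \eqref{two}, \eqref{diag} and \eqref{mom}. For every admissible $T$ we get
\begin{equation}\label{heavy}
\Bigl\|U(F_{>0})-\vol(B)\sum_kJ(\om_k)(\xi_k^2-\sigma_k^2)\Bigr\|_{L^2}=o\bigl(\sqrt{n\beta}\bigr).
\end{equation}
Set $\mathcal J=\sum_kJ(\om_k)(N_k^2-1)$. On $\eE$, the sum in \eqref{heavy} differs from $\mathcal J$ by a deterministic quantity of size $O(n\nu)$.

\smallskip\noindent(i) Let $p_j=\bP[2^{j-1}<|N|\le2^j]$. The sequence $4^jp_j$ tends to $0$ and is not eventually zero. So there are infinitely many $j$ such that $p_j>0$ and $4^ip_i\le4^jp_j$ for all $i\ge j$. Along these $j$, take
\[
T=2^j,\qquad L=\lceil p_j^{-1/m}\rceil .
\]
Then $np_j\to1$ and $\tau\to0$. For $t\ge T$ we have $\bE[|N|;|N|>t]\le2T^2p_j/t$. By \eqref{pi}, $\pi_k\le4p_j\br{\om_k}^{-2m}$, so $\bP[\eE]\ge c$. Moreover $\beta':=\bE[N^4;|N|\le T]\ge T^4p_j/16$, whence
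\[
\beta'\le\beta\le\beta'+2T^4p_j\le33\beta',\qquad T^4\le16n\beta .
\]

Conditionally on $\eE$, the $N_k$ are independent and $\var(N_k^2)\ge\beta'-C$. Since $\sum_kJ(\om_k)^2\sim n\Upsilon$, the conditional variance of $\mathcal J$ is at least $cn\beta$. Its conditional fourth central moment is at most $C(n\beta)^2+Cn\beta T^4\le C(n\beta)^2$. The Paley--Zygmund inequality, applied to $(\mathcal J-b)^2$, yields
\[
\inf_{b\in\bR}\bP\bigl[\,\eE\cap\{|\mathcal J-b|\ge c\sqrt{n\beta}\}\,\bigr]\ge c .
\]
By Lemma \ref{exact} and \eqref{heavy}, on $\eE$ minus an event of probability $o(1)$, the difference $Z(X^\hbar,B)-\vol(B)\mathcal J$ is within $o(\sqrt{n\beta})$ of a deterministic number. Since $\beta\to\infty$, this proves (i).

\smallskip\noindent(ii) Write $b=b_{\lfloor n\rfloor}$. The classical description of domains of attraction \cite[XVII.5]{Fe} gives $b/\sqrt n\to\infty$ and $b/n\to0$. For fixed $A\ge1$ it also gives
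\begin{equation}\label{feller}
n\bE[N^4;N^2\le Ab]=O_A(b^2),\qquad\limsup\frac nb\,\bE[N^2;N^2>Ab]\le CA^{1-\alpha}.
\end{equation}
Take $T^2=Ab$. Then $n\beta=O_A(b^2)$ and $\limsup n\nu/b\le CA^{1-\alpha}$. By \eqref{pi}, $\bP[\eE^c]\le Cn\nu/T^2$, whose upper limit is at most $CA^{-\alpha}$. In \eqref{reduce} and \eqref{heavy}, let $\hbar\to0$ and then $A\to\infty$. We obtain
\[
\bigl(\Delta^\hbar(B)-\vol(B)\mathcal J\bigr)/b\to0\quad\text{in probability}.
\]
Let $\chi$ be the characteristic function of $N^2-1$. Then $n\log\chi(t/b)\to-\Psi(t)$ locally uniformly. From $|e^{ix}-1-ix|\le2\min(x^2,|x|)$ and \eqref{feller}, we get $n|\log\chi(t/b)|\le C|t|$ for bounded $t$. Hence
\[
\log\bE e^{it\mathcal J/b}=\sum_k\log\chi\bigl(tJ(\om_k)/b\bigr)\to-\int\Psi\bigl(tJ(\om)\bigr)d'\om .
\]
The limit law is nondegenerate because $\Upsilon>0$.\qed

\subsection{Proof of Corollary \ref{cor}}
Take $m=1$, $\hbar=1/d$ and $w(\om)=\om^{-2}\mathbf 1_{\{|\om|\le2\pi\}}$. The derivative of $X^\hbar$ is a constant multiple of $P_d(-2\pi\theta)$, with $A_k=N_k$ and $B_k=N_{-k}$. We have $\bar Z_\hbar=2(d^{-3}\sum_{k\le d}k^2)^{1/2}=2/\sqrt3+O(1/d)$. By \eqref{radial}, $J(2\pi t)=(3t^2-1)/(2\sqrt3)$ for $|t|\le1$, so $\Upsilon=2/15$.

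Since $Z_d\le2d$, the argument of Subsection \ref{ss:mom} applies to $Z_d$ in place of $Z^*$. The Gaussian case identifies $S$ with $c_G$. The last assertion follows from Theorem \ref{th3}(ii), with $\alpha=p/2$, and the convergence of types theorem.\qed

\appendix
\section{Proof of Proposition \ref{key}}\label{app}

By (W2) and evenness, $w$ is smooth and positive near some closed cube $\eC\subset\bR^m$ on which the first coordinate is positive. The set $I=\{k:\om_k\in\eC\}$ is a discrete box with sides comparable to $L$, and all its points satisfy $k\succ0$.

Let $V$ be a vector as in (i) or (ii), and write $t\cdot V=\sum_kb_k\xi_k$. As in \eqref{vk}, for $k\in I$ we have
\[
h(k):=b_{-k}+ib_k=g_1(\om_k)e^{i\om_k\cdot x}+g_2(\om_k)e^{i\om_k\cdot y}.
\]
If $V$ is local with symbol $g$, then $g_1=\sqrt{2w/n}\;t\cdot g$, and we take $g_2=0$, $y=x$. If $V=(\Xi(x),\Xi(y))$ and $t=(t_1,t_2)$, then $g_j=\sqrt{2w/n}\;t_j\cdot s$. In that case we assume, by symmetry, that $|t_1|\ge|t_2|$.

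\smallskip\noindent{\bf Step 1. Nondegeneracy.}
Set $M=|t|/\sqrt n$. We claim that, for all $p$ and all $\mu\in\bC$,
\begin{equation}\label{nd}
\|g_j\|_{C^p(\eC)}\le C_pM,\qquad\sum_{k\in I}\bigl|g_1(\om_k)e^{i\om_k\cdot x}+\mu g_2(\om_k)e^{i\om_k\cdot y}\bigr|^2\ge cnM^2 .
\end{equation}
The upper bound is clear. For local vectors, the lower bound follows from analyticity, compactness and the convergence of Riemann sums.

In the two-point case, let $u\in[-L/2,L/2]^m$ represent $y-x$, so that $|u|\ge\delta$. It suffices to bound
\[
n^{-1}\sum_{k\in I}\bigl|P_1(\om_k)+P_2(\om_k)e^{i\om_k\cdot u}\bigr|^2
\]
from below, for complex polynomials of degree at most $2$ with $\|P_1\|+\|P_2\|=1$. Suppose that it tends to $0$ along a sequence $\hbar\to0$. We may assume that $P_1$ and $P_2$ converge. If $u$ has a finite limit point, then the limits satisfy $P_1+P_2e^{i\om\cdot u}=0$ on $\eC$ with $u\neq0$, which is impossible. If $|u|\to\infty$, sum by parts in the direction of the largest coordinate of $u$. The cross term is $O(1/|u|)$, so the limit is $\int_\eC(|P_1|^2+|P_2|^2)d'\om>0$. This proves \eqref{nd}. Taking $\mu=1$ gives $\Gamma\ge c$.

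\smallskip\noindent{\bf Step 2. An arithmetic lemma.}

\begin{lemma}\label{arith}
Suppose that $h$ satisfies \eqref{nd} for some $M>0$, and set $E=\sum_{k\in I}\dist(h(k),\bZ[i])^2$. There exists $M_0>0$ such that $E\ge cnM^2$ if $M\le M_0$. If $x\notin\fM$ and $M_0<M\le n^{K+1}$, then $E\ge cL^{\eta/2}$.
\end{lemma}

\begin{proof}
Choose $M_0$ so that $M\le M_0$ implies $|h|\le1/2$. The first claim then follows from \eqref{nd}.

Let $M>M_0$. By Dirichlet's theorem there is an integer $1\le q\le L^\eta$ such that all coordinates of $qx/L$ and $qy/L$ are within $CL^{-\eta/(2m)}$ of integers. Since $x\notin\fM$, there is an index $j$ with $\theta:=\dist(qx_j/L,\bZ)>L^{2\eta-1}$. Set $l=q\lfloor1/(2\theta)\rfloor$. Then
\[
q\le l\le L^{1-\eta},\qquad|e^{2\pi ilx_j/L}-1|\ge1 .
\]
Let $\mathsf D_af(k)=f(k+a\mathbf e_j)-f(k)$, where $\mathbf e_j$ is the $j$-th basis vector. With $\zeta=e^{2\pi iax_j/L}$ we have
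\[
\mathsf D_a^p\bigl(g_1(\om_k)e^{i\om_k\cdot x}\bigr)=e^{i\om_k\cdot x}(\zeta-1+\zeta\mathsf D_a)^pg_1(\om_k),\qquad
|\mathsf D_a^{p}g_1(\om_k)|\le C_pM(a/L)^p,
\]
as long as the points involved lie in $I$. The same holds for $g_2$ and $y$. We can therefore fix $p$, depending only on $K$ and $m$, such that
\begin{equation}\label{diff}
|\mathsf D_q^ph|\le CML^{-p\eta/(2m)}<\tfrac12,\qquad \mathsf D_l^ph=\tilde h+O(ML^{-\eta}),
\end{equation}
where
\[
\tilde h(k)=(e^{2\pi ilx_j/L}-1)^pg_1(\om_k)e^{i\om_k\cdot x}+(e^{2\pi ily_j/L}-1)^pg_2(\om_k)e^{i\om_k\cdot y}.
\]
By \eqref{nd}, $|\tilde h|\le CM$ and $\sum_I|\tilde h|^2\ge cnM^2$.

Let $z(k)\in\bZ[i]$ be a point nearest to $h(k)$. Fix $0<\ve_0<2^{-p-1}$, and call $k$ \emph{bad} if $|h(k)-z(k)|>\ve_0$. Suppose that there are fewer than $L^{\eta/2}$ bad points. Then, for all $k\in I$ with $O(l(L^{\eta/2}+L^{m-1}))=o(n)$ exceptions, the segment from $k$ to $k+pl\mathbf e_j$ lies in $I$ and contains no bad point.

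On such a segment $|\mathsf D_q^pz|<1$, and so $\mathsf D_q^pz=0$. Since $q$ divides $l$, the operator $\mathsf D_l^p$ is a sum of translates of $\mathsf D_q^p$ supported in the segment. Hence $\mathsf D_l^pz(k)=0$ and $|\mathsf D_l^ph(k)|\le2^p\ve_0$. Now \eqref{diff} gives
\[
cnM^2\le\sum_I|\tilde h|^2\le Cn\ve_0^2+o(nM^2).
\]
Since $M>M_0$, this is false if $\ve_0$ is a small enough constant. So there are at least $L^{\eta/2}$ bad points, and $E\ge\ve_0^2L^{\eta/2}$.
\end{proof}

\noindent{\bf Step 3. Characteristic functions.}
Let $\chi_k$ be the characteristic function of $\xi_k$, and set $\Theta(t)=\sum_k(1-|\chi_k(b_k)|^2)$. Let $N'$ be an independent copy of $N$. Fix $T_0$ such that the event $\mathcal A=\{|N|,|N'|\le T_0,\ |N-N'|\ge1/T_0\}$ has positive probability. For small $\hbar$ we have $T_k\ge T_0$ and $\bP[\iota_k=0]\ge1/2$. Therefore
\[
1-|\chi_k(b)|^2\ge\tfrac14\bE\bigl[1-\cos b(N-N');\mathcal A\bigr]\ge2\,\bE\Bigl[\dist\Bigl(\frac{N-N'}{2\pi}\,b,\bZ\Bigr)^2;\mathcal A\Bigr].
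\]
Sum over $k\in I\cup(-I)$ and apply Lemma \ref{arith} to $(N-N')h/(2\pi)$. We obtain
\begin{equation}\label{Theta}
\begin{aligned}
\Theta(t)&\ge c|t|^2&&\text{for }|t|\le c\sqrt n,\\
\Theta(t)&\ge c\min(|t|^2,L^{\eta/2})&&\text{for }|t|\le n^{K+1},\ \text{ if }x,y\notin\fM .
\end{aligned}
\end{equation}

For tame scalars $W_1,\dots,W_p$ we claim that
\begin{equation}\label{weighted}
\bigl|\bE[W_1\cdots W_pe^{it\cdot V}]\bigr|\le C(1+|t|)^pe^{-\Theta(t)/2}.
\end{equation}
Expand the product, and partition the $p$ factors into blocks that carry the same index $k$. At most $p$ indices occur in a given term. Since $|\chi_k|\le e^{-(1-|\chi_k|^2)/2}$, the remaining indices contribute a factor of at most $e^{-(\Theta-p)/2}$. A block of size $j$, summed over its index, contributes at most $n^{-j/2}\sum_ka_k|\bE\xi_k^je^{ib_k\xi_k}|$, where $a_k$ decays faster than every power of $\br{\om_k}$. For $j=1$ this is $O(|t|)$, because $|\bE\xi_ke^{ib_k\xi_k}|\le|b_k|\sigma_k^2$. For $j\ge2$ it is $O(\tau^{j-2})$, because $|\xi_k|\le2T_k$. This proves \eqref{weighted}. The case $t=0$ bounds the moments of tame vectors.

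\smallskip\noindent{\bf Step 4. Proof of (i).}
Let $\varrho=n^{-1/4}$ or $\varrho=n^{-K}$, according to the case. By covering, it suffices to treat a cube of side $\varrho$, centered at $z_0$, say. Choose a Schwartz function $\psi\ge0$ on $\bR^d$ with $\psi\ge1$ on $[-1,1]^d$ and with Fourier transform supported in the unit ball. By \eqref{Theta} and \eqref{weighted}, for integer $p$,
\[
\bE\Bigl[(1+|W|^2)^p\psi\Bigl(\frac{V-z_0}\varrho\Bigr)\Bigr]\le C\varrho^d\int_{|t|\le1/\varrho}(1+|t|)^{2p}e^{-\Theta(t)/2}dt\le C\varrho^d .
\]

\smallskip\noindent{\bf Step 5. Proof of (ii).}
The characteristic function of $V+n^{-K}G$ is
\[
\hat{\mathsf p}(t)=e^{-n^{-2K}|t|^2/2}\prod_k\chi_k(b_k).
\]
First let $|t|\le\lambda^{-1/10}\le Cn^{1/10}$. Then $|b_k|\le Cn^{-2/5}$. In that range $|\chi_k-1|\le1/2$, so $|(\log\chi_k)^{(j)}|\le C_j\bE|\xi_k|^j$ for $j\ge1$. Taylor's formula gives
\[
\hat{\mathsf p}(t)=e^{-t\cdot\Gamma t/2}e^{A(t)},\qquad A=A_3+A_4+\mathcal R,
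\]
where $A_j$ is a homogeneous polynomial of degree $j$. By \eqref{mom} and $\bE|\xi_k|^3\le\sigma_k(\bE\xi_k^4)^{1/2}$, the coefficients of $A_3$ are $O(\sqrt\lambda)$ and those of $A_4$ are $O(\lambda)$. For every multi-index $a$, \eqref{mom} also gives
\[
|\partial^a\mathcal R(t)|\le C_a\lambda\tau(1+|t|)^5 .
\]
Here $\mathcal R$ absorbs the term $-n^{-2K}|t|^2/2$. In particular, $A$ and its derivatives are $O(\sqrt\lambda(1+|t|)^5)=O(1)$. Set $P=1+A_3+A_4+\frac12A_3^2$. Since $\lambda^{3/2}\le\lambda\tau$, we get
\[
|\partial^a(e^A-P)(t)|\le C_a\lambda\tau(1+|t|)^{15},\qquad|t|\le\lambda^{-1/10}.
\]

On $\{|t|>\lambda^{-1/10}\}$, every derivative of $\hat{\mathsf p}$ has $L^1$ norm $O(\lambda^2)$. For $|t|\le n^{K+1}$ this follows from \eqref{Theta}, \eqref{weighted} and $\lambda\ge c/n$. For larger $t$ it follows from the Gaussian factor and the bounded moments of $V$. The same bound holds for the derivatives of $Pe^{-t\cdot\Gamma t/2}$, because $\Gamma\ge c$. Altogether,
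\[
\int\bigl|\partial^a\bigl(\hat{\mathsf p}(t)-P(t)e^{-t\cdot\Gamma t/2}\bigr)\bigr|\,dt\le C_a\lambda\tau\qquad\text{for every }a .
\]
Fourier inversion yields (ii), with $\eL_3,\eL_4,\eL_6$ the operators corresponding to $A_3$, $A_4$ and $\frac12A_3^2$.\qed

\section*{Notation}
\begin{itemize}
\item $\bE[X;\mathcal A]$ stands for $\bE[X\mathbf 1_{\mathcal A}]$.
\item $|A|$ is the Lebesgue measure of a subset of $\bR^d$ or $\bT_L$, and $\vol$ is the Lebesgue measure on $\bT^m$.
\item For a matrix $H$, $|H|$ is the Euclidean norm and $\|H\|$ is the operator norm.
\item $\mathcal N(0,v)$ is the centered normal law with variance $v$.
\item Unless stated otherwise, $k$ ranges over $\bZ^m\setminus0$.
\end{itemize}

\end{document}
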